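\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Proof}{\noindent\textbf{Proof. }}
\newcommand{\EProof}{\hfill$\Box$\medskip}
\newcommand{\Step}[1]{\smallskip\noindent\textbf{Step #1. }}
\newtheorem{Def}{Definition}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]

\title{Stochastic differential inclusions with white noise and an arbitrary convex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
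\footnotetext{AMS subject classifications. 60H15, 60J46, 60H07, 47J22.}

\section*{R\'esum\'e}
On r\'esout, dans un espace de Hilbert, l'inclusion diff\'erentielle dirig\'ee par un bruit blanc et associ\'ee \`a un potentiel convexe dont le domaine est de mesure gaussienne strictement positive. Aucune r\'egularit\'e n'est demand\'ee. On obtient une solution forte, l'unicit\'e trajectorielle parmi les solutions d'\'energie et la convergence de la p\'enalisation. Plus g\'en\'eralement, la diffusion associ\'ee \`a toute mesure log-concave est une fonction de son bruit.

\section*{Abstract}
We solve the inclusion $\dd X+AX\dd t+\partial U(X)\dd t\ni\sqrt2\,\dd W$ in a Hilbert space, where $W$ is a cylindrical Wiener process and $U$ is any lower semicontinuous convex function whose domain has positive Gaussian measure. This includes reflection in any closed convex set of positive measure, even one with empty interior and infinite perimeter. For every initial condition in the support of the Gibbs measure we obtain a strong solution, pathwise uniqueness among energy solutions, and convergence in probability of the penalized equations. More generally, the diffusion attached to any log-concave measure on a Hilbert space is a function of its noise, and depends continuously in probability on the measure.

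\section*{Introduction and main results}
Many stochastic partial differential equations with a constraint or a singular monotone drift can be written as
\begin{equation}\label{incl}
\dd X+AX\,\dd t+\partial U(X)\,\dd t\ni\sqrt2\,\dd W,\qquad X_0=x,
\end{equation}
in a Hilbert space $H$. Here $A$ is positive and self-adjoint with $A^{-1}$ of trace class, $W$ is a cylindrical Wiener process, and $U:H\to(-\infty,+\infty]$ is convex. If $U$ vanishes on a closed convex set and is infinite elsewhere, \eqref{incl} describes normal reflection in that set. The expected invariant measure is
\begin{equation}\label{gibbs}
\nu(\dd x)=Z^{-1}e^{-U(x)}\mu(\dd x),\qquad \mu=\mathcal N(0,A^{-1}),
\end{equation}
which makes sense as soon as $\mu(U<\infty)>0$.

In finite dimension this condition says that the domain of $U$ has an interior point, and nothing more is needed to solve \eqref{incl} (see \cite{Tanaka} and \cite{Cepa}). No such general theorem has been available in infinite dimension. The problem goes back to the work of Da Prato in the nineties; its history is told in \cite{Zhist}, where it is noted that much remains open.

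To our knowledge, strong solutions have been obtained only in three kinds of situation.
\begin{itemize}
\item The drift takes its values in $H$ and is square integrable (\cite{DPR}, \cite{DFRV}). This excludes reflection.
\item The constraint set has an interior point in $H$, or its boundary is regular in a suitable sense (\cite{BDT}, \cite{RZZ}; see \cite{LLZ} for recent work in this direction).
\item The constraint acts on the values of a continuous function, so that the reflection is a measure in space and time (\cite{NP}, \cite{DZ}, \cite{G}, \cite{DG}, \cite{Boun}).
\end{itemize}
In each case uniqueness comes from pairing the singular term with the difference of two solutions. For a general $U$ there is no duality in which to do this. A convex set of positive Gaussian measure may even have infinite perimeter \cite{CLMN}.

A different general result is due to Ambrosio, Savar\'e and Zambotti \cite{ASZ}. They attach a reversible Markov process to every log-concave measure, and show that its law depends continuously on the measure. That theory concerns laws. It does not say whether the process is determined by its noise, or whether two approximations driven by the same noise are close.

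In this article we answer both questions positively, for every log-concave measure (Theorem \ref{T1}). We then solve \eqref{incl} under the sole condition $\mu(U<\infty)>0$ (Theorem \ref{T2}). Section \ref{S4} gives three consequences: convergence of the penalization, non-gradient perturbations, and well-posedness of a two-dimensional Cahn-Hilliard equation with white noise and exponential nonlinearity.

Our starting point is the method of Debussche and Gouden\`ege \cite{DG} for the Cahn-Hilliard equation with two reflections, which builds on \cite{DZ}. Their singular drift has no sign, and there is no comparison principle. They work with stationary gradient approximations, and bound the singular term only in $L^1$, by testing it against a finite dimensional smoothing of the solution. The lemma of Gy\"ongy and Krylov then gives a stationary strong solution, and absolute continuity of the transition probabilities gives the other initial conditions. We keep this scheme, and show that an $L^1$ bound along finite dimensional directions holds for every convex potential (Lemma \ref{L1}).

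The step of \cite{DG} which does not survive is pathwise uniqueness, and we replace it by two arguments. First, we drive two solutions by noises with correlation $\theta<1$. Their covariance is then a power series in $\theta$ which depends only on the semigroup, and convexity shows that no mass is lost as $\theta\to1$. Such expansions go back to Veretennikov and Krylov \cite{VK} and to Le Jan and Raimond \cite{LJR}, and the role of stability under resampling of the noise is taken from Tsirelson \cite{Tsi}. Second, we identify the Sobolev space of $\nu$ by applying the stability theorem of \cite{ASZ} to the \emph{conditional} measures of $\nu$ (Proposition \ref{HW}). For convex sets which are open in the Cameron-Martin directions, a result of this type is due to Hino \cite{Hino}.

Uniqueness for \eqref{incl} is proved among solutions which satisfy two a priori bounds, modelled on the energy solutions of \cite{GJ} and \cite{GP}. These solutions are not assumed to be Markov, stationary or reversible. We do not know whether the two bounds can be dropped for a general $U$.

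\section{Preliminaries}\label{S1}

Let $H$ be a separable real Hilbert space with orthonormal basis $(e_k)$. We write $x_k=\langle x,e_k\rangle$, and $\pi_N$ for the projection on $H_N=\operatorname{span}(e_1,\dots,e_N)$. The class $\cC$ consists of the functions $g\circ\pi_N$ with $g\in C_b^\infty(H_N)$. A cylindrical Wiener process is a sequence $W=(W_k)$ of independent Brownian motions relative to the given filtration.

A probability measure $\nu$ on $H$ is log-concave if its finite dimensional marginals are. It then has moments of all orders. It is non-degenerate if no closed affine hyperplane has full measure. We denote its support by $K$, the norm of $L^2(\nu)$ by $\|\cdot\|$, and we set
\[
\cE(f,g)=\int\langle\nabla f,\nabla g\rangle\,\dd\nu,\qquad f,g\in C^1_b(H).
\]
We write $\nu_n\Rightarrow\nu$ when $\nu_n\to\nu$ weakly on $H$, and the $\nu_n$ are non-degenerate log-concave measures either on $H$, or on subspaces $H_{N_n}$ which exhaust $H$. Objects attached to $\nu_n$ carry an index $n$, and are defined in the space where $\nu_n$ is non-degenerate.

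We use the following results of \cite[Theorems 1.2 and 1.5]{ASZ}. Let $\nu$ be log-concave and non-degenerate.
\begin{itemize}
\item[(A1)] The form $\cE$ is closable in $L^2(\nu)$. The semigroup of its closure is given by Markov kernels $P_t(x,\cdot)$ on $K$, and $P_tF$ is continuous on $K$ for $t>0$ and $F$ bounded Borel.
\item[(A2)] If $\nu_n\Rightarrow\nu$, $x_n\in K_n$ and $x_n\to x\in K$, then $P^n_tF(x_n)\to P_tF(x)$ for all $t>0$ and $F\in C_b(H)$.
\end{itemize}
The class $\cC$ is dense in $D(\cE)$. We denote the generator by $\cL$.

We also need some standard facts on Dirichlet forms (\cite{MR}, \cite[Chapter 5]{FOT}). The form $\cE$ is quasi-regular and local, so the stationary process $X$ with semigroup $P_t$ has continuous paths in $H$. For $u\in D(\cE)$ one has Fukushima's decomposition
\[
u(X_t)-u(X_0)=M^u_t+R^u_t,\qquad \E(R^u_t)^2=o(t).
\]
The additive functionals $M^u$ are martingales, with $\langle M^u,M^v\rangle_t=2\int_0^t\langle\nabla u,\nabla v\rangle(X_s)\dd s$. If $u\in D(\cL)$ then $R^u_t=\int_0^t\cL u(X_s)\dd s$. In general $R^u$ is a limit of such integrals, so its increments are unchanged by time reversal. The resulting Lyons-Zheng decomposition gives, with a universal constant,
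\begin{equation}\label{LZ}
\E|u(X_t)-u(X_s)|^4\le C|t-s|^2\qquad\text{if }|\nabla u|\le1.
\end{equation}

\begin{Def}\label{D1}
A pair $(X,W)$ on a filtered probability space is a stationary solution for $\nu$ if $W$ is a cylindrical Wiener process, $X$ is continuous and adapted, $X_0$ has law $\nu$, and:
\begin{itemize}
\item[(a)] $\E[F(X_{s+t})\,|\,\F_s]=P_tF(X_s)$ for all $s,t\ge0$ and $F\in C_b(H)$;
\item[(b)] $M^{x_k}=\sqrt2\,W_k$ for all $k$.
\end{itemize}
\end{Def}
By (a), each $M^u$ is an $(\F_t)$-martingale. When $\nu$ has a smooth density $e^{-\Psi}$ in finite dimension, these are the stationary solutions of $\dd X=-\nabla\Psi(X)\dd t+\sqrt2\,\dd W$.

\begin{Th}\label{T1}
Let $\nu$ be a non-degenerate log-concave measure on $H$, and $W$ a cylindrical Wiener process. There is a continuous random field $X:[0,\infty)\times K\to K$, adapted to the filtration of $W$, with $X(0,x)=x$ and the following properties.
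\begin{itemize}
\item[(i)] For each $x$, $X(\cdot,x)$ is a Markov process with semigroup $P_t$. Moreover $|X(t,x)-X(t,y)|\le|x-y|$.
\item[(ii)] If $\xi$ has law $\nu$ and is independent of $W$, then $(X(\cdot,\xi),W)$ is a stationary solution. Every stationary solution $(Y,W)$ satisfies $Y=X(\cdot,Y_0)$ almost surely.
\item[(iii)] If $\nu_n\Rightarrow\nu$, $x_n\in K_n$ and $x_n\to x\in K$, then the fields built from the same $W$ satisfy, for all $T$,
\[
\sup_{t\le T}|X^n(t,x_n)-X(t,x)|\to0\quad\text{in probability}.
\]
\end{itemize}
\end{Th}

We now turn to \eqref{incl}. Let $Ae_k=\lambda_ke_k$, with $\lambda_k>0$ and $\sum\lambda_k^{-1}<\infty$. Our only assumption on the potential is:
\begin{itemize}
\item[(H)] $U$ is convex, Borel, bounded below by a continuous affine function, and $\mu(U<\infty)>0$.
\end{itemize}
The affine bound is automatic when $U$ is lower semicontinuous. Under (H), the measure \eqref{gibbs} is log-concave by the Pr\'ekopa-Leindler inequality, and it is non-degenerate.

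For a given $N$ we decompose $x=z+y$ with $z=\pi_Nx$, and consider the convex section
\[
C_N(x)=C_y=\{z'\in H_N:\ U(z'+y)<\infty\}.
\]
We denote by $\nabla_NU(x)$ the gradient of $U(\cdot+y)$ at $z$, when it exists.

\begin{Def}\label{D2}
A pair $(X,W)$ on a filtered probability space is a weak solution of \eqref{incl} if $W$ is a cylindrical Wiener process and, for every $N$:
\begin{itemize}
\item[(a)] $X$ is adapted, continuous in $H$, and $X_0=x$;
\item[(b)] there are an adapted atomless Radon measure $\ell^N$ on $(0,\infty)$ and a process $n^N$ such that, for $0<s<t$,
\[
\pi_N(X_t-X_s)=-\int_s^t\big(A\pi_NX_r+\nabla_NU(X_r)\big)\dd r-\int_s^tn^N_r\,\ell^N(\dd r)+\sqrt2\,\pi_N(W_t-W_s),
\]
the integrals being absolutely convergent;
\item[(c)] for $\ell^N$-almost every $r$, the point $\pi_NX_r$ lies on the boundary of $C_N(X_r)$, and $n^N_r$ is an outward unit normal at this point.
\end{itemize}
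It is a strong solution if $X$ is adapted to the filtration of $W$.
\end{Def}

A test field is a finite sum $\mathbf f(r,x)=\sum\varphi_i(r)f_i(x)e_{k_i}$ with $\varphi_i$ of class $C^1$ and $f_i\in\cC$. For a weak solution and $0<s<T$, we define the Stieltjes integral
\[
J(\mathbf f)=\int_s^T\dv\mathbf f(r,X_r)\,\dd r+\int_s^T\big\langle\mathbf f(r,X_r),\dd(X_r-\sqrt2\,W_r)\big\rangle .
\]
\begin{Def}\label{D3}
A weak solution is an energy solution if, for all $0<s<T$, there is a constant $C$ such that:
\begin{itemize}
\item[(d)] for $r\in[s,T]$, the law of $X_r$ has a density of norm at most $C$ in $L^2(\nu)$;
\item[(e)] $\E|J(\mathbf f)|\le C\|\mathbf f\|_{L^2([s,T]\times H,\,\dd r\otimes\nu)}$ for every test field $\mathbf f$.
\end{itemize}
\end{Def}

\begin{Th}\label{T2}
Assume (H), let $\nu$ be given by \eqref{gibbs}, and let $x\in K$. The process $X(\cdot,x)$ of Theorem \ref{T1} is a strong energy solution of \eqref{incl}. Every energy solution with initial condition $x$ and noise $W$ is equal to $X(\cdot,x)$ almost surely.
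\end{Th}

\begin{Rem}
If $U$ is the indicator, in the convex sense, of a closed convex set $C$, then $X$ stays in $C$, the term $\nabla_NU$ vanishes, and (c) is Skorokhod's condition. The support $K$ can be smaller than $C$. For instance, take a compact convex set $C_0$ with $\mu(C_0)>0$, and let $C$ be the convex hull of $C_0$ and of a point outside its linear span. This span has full measure, so $K\subset C_0$.
\end{Rem}

\section{Proof of Theorem \ref{T1}}\label{S2}

\subsection{Limits of stationary solutions}

We begin with two identities satisfied by every stationary solution. We use them also for functions $F$ with values in a Hilbert space, coordinate by coordinate.

\begin{Le}\label{Lrep}
Let $(X,W)$ be a stationary solution. For $F\in L^2(\nu)$,
\begin{equation}\label{rep}
F(X_t)=P_tF(X_0)+\sqrt2\int_0^t\langle\nabla P_{t-s}F(X_s),\dd W_s\rangle .
\end{equation}
Moreover, if $\Delta$ denotes the increment over an interval of length $\delta$,
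\begin{equation}\label{zero}
\E\big|\Delta X_k-\sqrt2\,\Delta W_k\big|^2=2\delta-\E|\Delta X_k|^2 .
\end{equation}
\end{Le}
\Proof For $u\in D(\cE)$, the martingale $M^u-\sqrt2\int\langle\nabla u(X),\dd W\rangle$ has zero bracket, so it vanishes. Let $F\in D(\cL)$, take a partition $(t_i)$ of $[0,t]$, and set $u_i=P_{t-t_{i+1}}F$. The increment of $P_{t-s}F(X_s)$ over $[t_i,t_{i+1}]$ is that of $M^{u_i}$, plus
\[
\int_{t_i}^{t_{i+1}}\big(\cL u_i(X_r)-P_{r-t_i}\cL u_i(X_{t_i})\big)\dd r .
\]
These remainders are martingale differences, of norm at most $(t_{i+1}-t_i)\|\cL F\|$. Refining the partition gives \eqref{rep}. The general case follows by density, since
\begin{equation}\label{iso}
\|F\|^2=\|P_tF\|^2+2\int_0^t\|\nabla P_{t-s}F\|^2\dd s .
\end{equation}
Now apply \eqref{rep} to $F=x_k$ on the given interval. We find
\[
\E\big[\Delta X_k\,\sqrt2\,\Delta W_k\big]=2\int_0^\delta\cE(x_k,P_sx_k)\dd s=2\int x_k(x_k-P_\delta x_k)\dd\nu=\E|\Delta X_k|^2 .
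\]
Expanding the square yields \eqref{zero}.\EProof

\begin{Le}\label{Llim}
Let $\nu_n\Rightarrow\nu$, and let $(X^n,W^n)$ be stationary solutions for $\nu_n$. The laws of the $X^n$ are tight in $C([0,\infty);H)$. Let $V^n$ be further continuous adapted processes. If $(X^n,W^n,V^n)$ converges in law to $(X,W,V)$, then $(X,W)$ is a stationary solution for $\nu$ in the filtration generated by $(X,W,V)$.
\end{Le}
\Proof Let $u_m(x)=|x-\pi_mx|$. By \eqref{LZ} and Kolmogorov's criterion, the processes $X^n_k$ and $u_m(X^n)$ have H\"older seminorms on $[0,T]$ which are bounded in $L^4$, uniformly in $n,k,m$. Since $(\nu_n)$ is tight, $u_m(X^n_t)\to0$ in probability as $m\to\infty$, uniformly in $n$ and $t$. Hence $\sup_{t\le T}u_m(X^n_t)\to0$ in probability, uniformly in $n$. Each $\pi_mX^n$ is tight, so tightness follows.

By Skorokhod's theorem we may assume that the convergence is almost sure. The limit $W$ is a cylindrical Wiener process in the stated filtration. If $\Theta$ is a bounded continuous functional of the three paths up to time $s$, and $\Theta^n$ is its value on the $n$-th triple, then
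\[
\E[\Theta^nF(X^n_{s+t})]=\E[\Theta^nP^n_tF(X^n_s)] .
\]
By (A2) we can pass to the limit, and we obtain condition (a) of Definition \ref{D1}.

By \eqref{LZ}, identity \eqref{zero} passes to the limit as well. Its right-hand side becomes $2\delta-2\int x_k(x_k-P_\delta x_k)\dd\nu$. This is $o(\delta)$, because $\cE(x_k,x_k)=1$. Therefore the martingale
\[
M^{x_k}-\sqrt2\,W_k=(X_k-X_k(0)-\sqrt2\,W_k)-R^{x_k}
\]
has increments of variance $o(\delta)$, uniformly in the position of the interval. It must vanish, which is condition (b).\EProof

\subsection{Pathwise uniqueness}

We first introduce smooth approximations. Let $\xi$ have law $\nu$, let $(\zeta_k)$ be standard Gaussian variables, and take all of them independent of each other and of the noise. Set
\[
\xi_n=\pi_n\xi+\frac1n\sum_{k\le n}\zeta_ke_k .
\]
Then $\xi_n\to\xi$ in $L^2$, and the law $\bar\nu_n$ of $\xi_n$ satisfies $\bar\nu_n\Rightarrow\nu$. Its density on $H_n$ is $e^{-\Psi_n}$, where $\Psi_n$ is smooth and $0\le D^2\Psi_n\le n^2$. Let $\bar X^n(t,x,W)$ be the solution of
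\[
\dd\bar X^n=-\nabla\Psi_n(\bar X^n)\dd t+\sqrt2\,\pi_n\dd W,\qquad\bar X^n_0=\pi_nx .
\]
Write $W^f=W+2^{-1/2}\int_0^\cdot f\,\dd s$. Since $\nabla\Psi_n$ is monotone,
\begin{equation}\label{contr}
|\bar X^n(t,x,W^f)-\bar X^n(t,y,W^g)|\le|x-y|+\int_0^t|f-g|\,\dd s .
\end{equation}

\begin{Prop}\label{PU}
Let $(X,W)$ and $(X',W)$ be stationary solutions for $\nu$ on the same filtered space, with $X_0=X_0'$. Then $X=X'$ almost surely.
\end{Prop}
\Proof

\Step{1} For $F\in L^2(\nu)$ with values in a Hilbert space, define
\[
c_0(t,F)=\|P_tF\|^2,\qquad r_0(t,F)=\|F\|^2,
\]
and then, for $q=c$ and $q=r$,
\[
q_{m+1}(t,F)=2\int_0^tq_m(s,\nabla P_{t-s}F)\,\dd s .
\]
These numbers are nonnegative and depend only on $\nu$, $t$ and $F$. By \eqref{iso} and induction, $r_m=c_m+r_{m+1}$. Thus $r_m$ decreases to
\[
r_\infty=\|F\|^2-\sum_{m\ge0}c_m .
\]

Let $\theta\in[0,1]$. Consider two stationary solutions $(X,W)$ and $(X',W')$ on one filtered space, with $X_0=X'_0$ and $\langle W_j,W'_k\rangle_t=\theta\delta_{jk}t$. Set $B_t(F)=\E\langle F(X_t),F(X'_t)\rangle$. By \eqref{rep},
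\[
B_t(F)=\|P_tF\|^2+2\theta\int_0^tB_s(\nabla P_{t-s}F)\,\dd s .
\]
Starting from $|B_t(F)|\le\|F\|^2$, we obtain by induction on $M$
\begin{equation}\label{series}
\Big|B_t(F)-\sum_{m<M}\theta^mc_m(t,F)\Big|\le\theta^Mr_M(t,F).
\end{equation}

\Step{2} We show that $r_\infty(t,F)=0$ when $F$ is real, bounded and Lipschitz. Fix $\theta<1$ and two cylindrical Wiener processes $W,W'$ with correlation $\theta$.

Given $\xi_n$, the variable $\Phi(W)=F(\bar X^n(t,\xi_n,W))$ is Lipschitz along the Cameron-Martin space, with constant $\sqrt{2t}\Lip F$, by \eqref{contr}. Its Malliavin derivative is bounded by this constant. If $\Phi_m$ is its component in the $m$-th Wiener chaos, we get $\sum m\,\E\Phi_m^2\le2t(\Lip F)^2$. Since $1-\theta^m\le m(1-\theta)$, it follows that
\[
\tfrac12\E|\Phi(W)-\Phi(W')|^2=\sum_m(1-\theta^m)\E\Phi_m^2\le2t(1-\theta)(\Lip F)^2 .
\]

By Lemma \ref{Llim}, a subsequence of $(\bar X^n(\cdot,\xi_n,W),W,\bar X^n(\cdot,\xi_n,W'),W')$ converges in law to a pair of solutions of the kind considered in Step 1. For this pair,
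\[
\|F\|^2-B_t(F)=\tfrac12\E|F(X_t)-F(X'_t)|^2\le2t(1-\theta)(\Lip F)^2 .
\]
As $\theta<1$, \eqref{series} gives $B_t(F)=\sum\theta^mc_m\le\sum c_m$. Hence $r_\infty\le2t(1-\theta)(\Lip F)^2$. The left-hand side does not depend on $\theta$, so it is zero.

\Step{3} For the two solutions of the statement, apply \eqref{series} with $\theta=1$ and let $M\to\infty$. We get $B_t(F)=\|F\|^2$, that is, $F(X_t)=F(X_t')$ almost surely. Bounded Lipschitz functions separate points and the paths are continuous, so $X=X'$.\EProof

\subsection{End of the proof of Theorem \ref{T1}}

We write $|\cdot|_T$ for the norm of $C([0,T];H)$, and omit $W$ from the notation.

\Step{1} Take two subsequences of $\bar X^n(\cdot,\xi_n)$. By Lemma \ref{Llim}, they are jointly tight with $W$, and every limit point consists of two stationary solutions with the same noise and the same initial value. These coincide by Proposition \ref{PU}. The lemma of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK} then shows that $\bar X^n(\cdot,\xi_n)$ converges in probability. By Lemma \ref{Llim} again, the limit $\hat X$ is a stationary solution driven by $W$.

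\Step{2} Let $x\in K$ and $\varepsilon>0$. By \eqref{contr},
\begin{equation}\label{transfer}
|\bar X^n(\cdot,x)-\bar X^m(\cdot,x)|_T\le|\bar X^n(\cdot,\xi_n)-\bar X^m(\cdot,\xi_m)|_T+|\xi_n-x|+|\xi_m-x| .
\end{equation}
On the event $\{|\xi-x|<\varepsilon\}$, the right-hand side is at most $2\varepsilon$ plus a term which tends to $0$ in probability. This event has positive probability and is independent of the left-hand side. Therefore $\bar X^n(\cdot,x)$ is Cauchy in probability. Call its limit $X(\cdot,x)$.

The limit is adapted to $W$ and starts from $x$. By (A2), $X(t,x)$ has law $P_t(x,\cdot)$. By \eqref{contr}, $|X(\cdot,x)-X(\cdot,y)|_T\le|x-y|$ almost surely. Extending from a countable dense subset of $K$, we obtain a continuous version with values in $K$.

Let $X^{(s)}$ be the field built from the noise $W_{s+\cdot}-W_s$. The flow property of $\bar X^n$ passes to the limit, by \eqref{contr} and the independence of the increments of $W$:
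\begin{equation}\label{flow}
X(s+t,x)=X^{(s)}(t,X(s,x)).
\end{equation}
This gives the Markov property in any filtration for which $W$ is a Wiener process, and proves (i).

By \eqref{contr} and independence, $\hat X=X(\cdot,\xi)$. Hence $(X(\cdot,\xi),W)$ is a stationary solution in any such filtration for which $\xi$ is $\F_0$-measurable. With Proposition \ref{PU}, this proves (ii).

\Step{3} Let $\nu_n\Rightarrow\nu$. Choose variables $\xi^n$ of law $\nu_n$, independent of $W$, which converge almost surely to a variable $\xi$ of law $\nu$. By Lemma \ref{Llim} and Proposition \ref{PU}, every limit in law of $(X^n(\cdot,\xi^n),X(\cdot,\xi))$ is carried by the diagonal. So the difference tends to $0$ in probability. Arguing as after \eqref{transfer}, with the contraction property (i), we may replace $\xi^n$ and $\xi$ by $x_n$ and $x$. This proves (iii).\EProof

\section{Proof of Theorem \ref{T2}}\label{S3}

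We assume (H) throughout this section. For fixed $N$, write $\mu=g_N(z)\dd z\otimes\mu^N(\dd y)$. Then
\[
\nu=p_y(z)\,\dd z\,\mu^N(\dd y),\qquad p_y(z)=Z^{-1}g_N(z)e^{-U(z+y)} .
\]
Each $p_y$ is bounded, integrable and log-concave. It is positive and locally Lipschitz in the interior of $C_y$.

\subsection{An $L^1$ estimate for the singular term}

The next lemma plays the role of the a priori estimate of \cite{DG}.

\begin{Le}\label{L1}
For every $k$ there is a signed measure $\sigma_k$ on $H$, of total variation at most $C\sqrt{\lambda_k}$, such that
\begin{equation}\label{ibp}
\cE(x_k,f)=\int\partial_kf\,\dd\nu=-\int f\,\dd\sigma_k,\qquad f\in C^1_b(H).
\end{equation}
For every $N$ we have $\nabla_NU\in L^1(\nu)$ and
\begin{equation}\label{struct}
(\sigma_k)_{k\le N}=-(A\pi_Nx+\nabla_NU)\,\nu-n_N\,\varsigma_N .
\end{equation}
Here $\varsigma_N$ is a finite positive measure, singular to $\nu$. It is carried by the points $x$ such that $\pi_Nx\in\partial C_N(x)$, and $n_N(x)$ is an outward unit normal at $\pi_Nx$.
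\end{Le}
\Proof By (H), $U(x)\ge-c-\langle a,x\rangle$ for some $c$ and $a$. So the density of $\nu$ is bounded by a constant times that of the product measure $\mathcal N(A^{-1}a,A^{-1})$, whose $k$-th factor has density at most $\sqrt{\lambda_k}$.

Let $k\le N$. On each line parallel to $e_k$, the function $p_y$ is unimodal, so its variation is at most twice its supremum. Integrating over the other coordinates gives
\[
\int|D_kp_y|(H_N)\,\mu^N(\dd y)\le C\sqrt{\lambda_k}.
\]
Thus $p_y$ has bounded variation for almost every $y$, and $\sigma_k=D_kp_y(\dd z)\mu^N(\dd y)$ satisfies \eqref{ibp}.

If $C_y$ has empty interior then $p_y=0$ almost everywhere. Otherwise $p_y$ is locally Lipschitz inside the convex set $C_y$ and zero outside. By the trace theorem for $BV$ functions \cite[Section 3.8]{AFP},
\[
Dp_y=-(Az+\nabla_NU)\,p_y\,\dd z-n\,p_y^*\,\mathcal H^{N-1}|_{\partial C_y},
\]
where $p^*_y\ge0$ is the interior trace and $n$ is the outward normal. The two terms are mutually singular. Integrating in $y$ gives the remaining claims.\EProof

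\subsection{Existence of energy solutions}

\Step{1} Let $(X,W)$ be a stationary solution. We use the following theorem of Fukushima \cite[Theorem 6.2]{Fuk}, as is done in \cite{RZZ}. Suppose that $\cE(u,f)=-\int f\dd\sigma$ for all $f\in C_b^1(H)$, where $\sigma$ is a finite signed measure. Then $|\sigma|$ charges no set of zero capacity, and $R^u$ is the continuous additive functional of finite variation with Revuz measure $\sigma$.

By Lemma \ref{L1} this applies to $u=x_k$. The measure $\varsigma_N\le\sum_{k\le N}|\sigma_k|$ charges no set of zero capacity, so it is the Revuz measure of a positive continuous additive functional $\ell^N$. The Revuz correspondence is linear and one-to-one. Therefore \eqref{struct} gives conditions (b) and (c) of Definition \ref{D2}, with $n^N_r=n_N(X_r)$.

\Step{2} Let $\mathbf f$ be a test field on $[s,T]$. The Stratonovich integral $I=\int_s^T\langle\mathbf f(r,X_r),\circ\,\dd X_r\rangle$ satisfies
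\[
I=\sqrt2\int_s^T\langle\mathbf f(r,X_r),\dd W_r\rangle+J(\mathbf f).
\]
Reverse time on $[s,T]$, in both $X$ and $\mathbf f$. The law of $X$ is unchanged. The integral $I$ changes sign, as one sees on its trapezoidal sums. The quantity $J(\mathbf f)$ is unchanged, because the increments of $X_k-\sqrt2\,W_k$ are those of $R^{x_k}$. Adding the two identities, we see that $-\sqrt2\,J(\mathbf f)$ is the sum of a forward and a backward It\^o integral of $\mathbf f$. Hence
\begin{equation}\label{ito}
\E|J(\mathbf f)|^2\le2\int_s^T\|\mathbf f(r,\cdot)\|^2\dd r .
\end{equation}

\Step{3} Let $x\in K$. Since $\Psi_n$ is convex, Wang's inequality \cite{Wang} holds for the semigroup of $\bar X^n$. By (A2) it passes to the limit:
\[
(P_tF(x))^2\le e^{|x-y|^2/2t}\,P_t(F^2)(y),\qquad y\in K,\ F\in C_b(H).
\]
Divide by the exponential and integrate with respect to $\nu(\dd y)$. This gives $|P_tF(x)|\le C(t,x)\|F\|$. So $P_t(x,\cdot)$ has a density in $L^2(\nu)$, whose norm is nonincreasing in $t$. This is condition (d).

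By \eqref{flow}, the joint law of $X(s+\cdot,x)$ and $W_{s+\cdot}-W_s$ has a square integrable density with respect to the law of a stationary solution. Conditions (b) and (c) therefore hold on $[s,\infty)$ for every $s>0$. Condition (e) follows from \eqref{ito} and the Cauchy-Schwarz inequality.\EProof

\subsection{Sobolev functions and finite dimensional sections}

Let $u\in L^2(\nu)$ and $v\in L^2(\nu;H)$. We say that $v$ is a sectional gradient of $u$ if, for every $N$ and $\mu^N$-almost every $y$, the function $u(\cdot+y)$ has distributional gradient $\pi_Nv(\cdot+y)$ in the interior of $C_y$. A sectional gradient is unique. If $u\in D(\cE)$, then $\nabla u$ is one, as follows by approximating $u$ with $C^1_b$ functions. The converse is also true.

\begin{Prop}\label{HW}
If $u$ has a sectional gradient $v$, then $u\in D(\cE)$ and $\nabla u=v$.
\end{Prop}
\Proof By truncation and lower semicontinuity of $\cE$, it suffices to prove that $\cE(u,u)\le\|v\|^2$ when $u$ is bounded. When $C_y$ has an interior point, let $\nu^y$ be the probability measure on $H_N$ proportional to $p_y\,\dd z$. Let $\cE^y$ and $P^y_t$ be its form and semigroup.

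\Step{1} We claim that, for almost every such $y$,
\begin{equation}\label{sect}
\cE^y\big(u(\cdot+y),u(\cdot+y)\big)\le\int|\pi_Nv(z+y)|^2\,\nu^y(\dd z).
\end{equation}
Fix an interior point $z_0$ of $C_y$. For $\rho<1$, set
\[
w_\rho(z)=z_0+\rho(z-z_0),\qquad u_\rho(z)=u(w_\rho(z)+y).
\]
The function $u_\rho$ is bounded, and locally in $W^{1,2}$ in a neighbourhood of $\overline{C_y}$. Cutting off at infinity and mollifying shows that $u_\rho\in D(\cE^y)$.

By log-concavity, $p_y(z)\le\kappa^{1-\rho}p_y(w_\rho(z))$ with $\kappa=\sup p_y/p_y(z_0)$. After a change of variables, $\cE^y(u_\rho,u_\rho)$ is thus at most $\rho^{2-N}\kappa^{1-\rho}$ times the right-hand side of \eqref{sect}. Finally $u_\rho\to u(\cdot+y)$ in $L^2(\nu^y)$ as $\rho\to1$, and the claim follows.

\Step{2} Define self-adjoint contractions of $L^2(\nu)$ by
\[
T^N_tF(z+y)=P^y_t[F(\cdot+y)](z).
\]
Apply the spectral theorem in each section, use \eqref{sect}, and integrate in $y$. This gives
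\begin{equation}\label{TN}
\int u\,(u-T^N_tu)\,\dd\nu\le t\|v\|^2 .
\end{equation}

Let $y_N=x-\pi_Nx$. The conditional law of $x$ given $y_N$, under $\nu$, is the translate of $\nu^{y_N}$ by $y_N$. Since $\mu$ is a product measure and $\nu\ll\mu$, the tail $\sigma$-field $\bigcap_N\sigma(y_N)$ is $\nu$-trivial. Apply the backward martingale theorem to a countable convergence determining family of functions. We find that these conditional laws converge weakly to $\nu$, for $\nu$-almost every $x$. As $y_N\to0$ in $H$, we get $\nu^{y_N}\Rightarrow\nu$.

Let $F,G\in\cC$. For $N$ large they depend only on $z$, so (A2) and dominated convergence give
\[
\int G\,T^N_tF\,\dd\nu=\int\Big(\int G\,P^{y_N}_tF\,\dd\nu^{y_N}\Big)\nu(\dd x)\longrightarrow\int G\,P_tF\,\dd\nu .
\]
By density, $T^N_t\to P_t$ in the weak operator topology. So \eqref{TN} holds with $P_t$ in place of $T^N_t$. Dividing by $t$ and letting $t\to0$ concludes the proof.\EProof

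\subsection{End of the proof of Theorem \ref{T2}}

Let $(Y,W)$ be an energy solution with $Y_0=x$, and let $J$ be its functional on $[s,T]$, where $0<s<T$. Fix a bounded $\F_s$-measurable variable $\Xi$. For $r\in[s,T]$, define $u_r$ by
\[
\E[\Xi\,F(Y_r)]=\int F\,u_r\,\dd\nu .
\]
By (d), $u_r$ is bounded in $L^2(\nu)$. It is weakly continuous in $r$, since $Y$ is continuous. By (e) and Riesz's theorem, there is $v\in L^2(\dd r\otimes\nu;H)$ such that, for all test fields,
\begin{equation}\label{riesz}
\E[\Xi\,J(\mathbf f)]=-\int_s^T\!\!\int\langle v_r,\mathbf f(r,\cdot)\rangle\,\dd\nu\,\dd r .
\end{equation}

\Step{1} We show that $v_r$ is a sectional gradient of $u_r$ for almost every $r$. Fix $N$, and write $Y_r=z_r+y_r$. Consider
\[
\mathbf f(r,z+y)=\varphi(r)\chi(y)\mathbf g(z),
\]
with $\varphi$ of class $C^1$, $\mathbf g\in C_c^\infty(H_N;H_N)$ and $\chi\in\cC$. By Definition \ref{D2}(b),
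\[
J(\mathbf f)=\int_s^T\varphi(r)\chi(y_r)\Big[\big(\dv\mathbf g(z_r)-\langle\mathbf g(z_r),Az_r+\nabla_NU(Y_r)\rangle\big)\dd r-\langle\mathbf g(z_r),n^N_r\rangle\,\ell^N(\dd r)\Big].
\]

This expression makes sense for every bounded Borel $\chi$, and we check that \eqref{riesz} extends to this case. Let $m$ be the random finite measure $(1+|\nabla_NU(Y_r)|)\dd r+\ell^N(\dd r)$ on $[s,T]$. Define a finite measure on the $y$-space by
\[
B\mapsto\nu(y\in B)+\E\big[(1+m([s,T]))^{-1}\,m(\{r:y_r\in B\})\big].
\]
Approximate $\chi$ in $L^1$ of this measure by uniformly bounded $\chi_j\in\cC$, and let $\mathbf f_j$ be the corresponding fields. Then $\mathbf f_j\to\mathbf f$ in $L^2(\dd r\otimes\nu)$, and $J(\mathbf f_j)\to J(\mathbf f)$ in probability. By (e), the latter convergence holds in $L^1$. So \eqref{riesz} holds for $\mathbf f$.

Now let $V$ be a finite set of points of $H_N$ with rational coordinates, and let $R$ be an integer. Take $\mathbf g$ supported in the interior of the convex hull of $V$. Take $\chi$ vanishing outside
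\[
S=\{y:\ |y|\le R,\ U(w+y)\le R\text{ for all }w\in V\}.
\]
For $y\in S$, the support of $\mathbf g$ is interior to $C_y$, so the term in $\ell^N$ vanishes by (c). By convexity and (H), $\nabla_NU$ is bounded on this support, uniformly in $y\in S$. Thus \eqref{riesz} reads
\[
\iint\varphi\chi\Big(\int u_r\dv(\mathbf g\,p_y)\,\dd z\Big)\mu^N(\dd y)\dd r=-\iint\varphi\chi\Big(\int\langle v_r,\mathbf g\rangle p_y\,\dd z\Big)\mu^N(\dd y)\dd r .
\]
So the two inner integrals are opposite for almost every $(r,y)\in[s,T]\times S$.

Let $V$, $R$ and $\mathbf g$ range over countable families. Every compact subset of the interior of $C_y$ is interior to the convex hull of some $V\subset C_y$. Hence the identity between the inner integrals holds, for almost every $(r,y)$, for all smooth $\mathbf g$ with compact support in the interior of $C_y$. It extends to Lipschitz $\mathbf g$. Since $p_y$ is positive and locally Lipschitz there, this proves the claim.

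\Step{2} By Proposition \ref{HW}, $u\in L^2(s,T;D(\cE))$ and $\nabla u_r=v_r$. Let $f\in\cC$, and let $\varphi$ be of class $C^1$ with $\varphi(T)=0$. Apply It\^o's formula to $\varphi(r)f(Y_r)$, multiply by $\Xi$, and use \eqref{riesz} with $\mathbf f=\varphi\nabla f$. We obtain
\[
-\varphi(s)\int fu_s\,\dd\nu=\int_s^T\varphi'(r)\int fu_r\,\dd\nu\,\dd r-\int_s^T\varphi(r)\,\cE(u_r,f)\,\dd r .
\]
By density this holds for all $f\in D(\cE)$. So $u$ is the variational solution of $\partial_ru=\cL u$ with initial value $u_s$, and therefore $u_r=P_{r-s}u_s$. As $\Xi$ is arbitrary and $P_t$ is symmetric,
\[
\E[F(Y_r)\,|\,\F_s]=P_{r-s}F(Y_s),\qquad0<s\le r .
\]

\Step{3} By Step 2 and (d), the law of $Y_{s+\cdot}$ has a square integrable density with respect to that of the stationary process. Under the stationary law, Theorem \ref{T1}(ii) says that the path is the field $X$ built from the noise $(M^{x_k}/\sqrt2)_k$, evaluated at the initial point. The same identity then holds for $Y_{s+\cdot}$.

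By the Markov property, $M^{x_k}(Y_{s+\cdot})$ is an $(\F_{s+t})$-martingale. It differs from $\sqrt2\,(W_k(s+\cdot)-W_k(s))$ by a continuous process of finite variation, because $R^{x_k}$ and $Y_k-\sqrt2\,W_k$ both have finite variation. The two martingales are therefore equal, and
\[
Y_{s+t}=X^{(s)}(t,Y_s).
\]
By \eqref{flow} and the contraction property,
\[
|Y_{s+t}-X(s+t,x)|\le|Y_s-X(s,x)| .
\]
The right-hand side tends to $0$ as $s\to0$. Hence $Y=X(\cdot,x)$.\EProof

\section{Approximations and perturbations}\label{S4}

Suppose that $U_n$ satisfies (H), is finite, and has a locally Lipschitz gradient. Then Definition \ref{D2} reduces to the classical equation
\begin{equation}\label{pen}
\dd X^n+AX^n\dd t+\nabla U_n(X^n)\dd t=\sqrt2\,\dd W,\qquad X^n_0=x,
\end{equation}
which has at most one continuous solution. By Theorem \ref{T2}, this solution exists and is the one given by Theorem \ref{T1}.

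\begin{Coro}\label{C1}
Let $U$ be convex and lower semicontinuous, with $\mu(U<\infty)>0$, and let
\[
U_n(x)=\inf_y\{U(y)+n|x-y|^2\}.
\]
For every $x\in K$, the solution of \eqref{pen} converges in probability in $C([0,T];H)$ to the energy solution of \eqref{incl}.
\end{Coro}
\Proof The $U_n$ increase to $U$ and have a common affine lower bound. By dominated convergence, their Gibbs measures converge to $\nu$. We conclude by Theorem \ref{T1}(iii).\EProof

The gradient structure is needed only for the singular part of the drift.

\begin{Coro}\label{C2}
Assume (H). Let $B:H\to H$ be bounded and Lipschitz, and let $x\in K$. On $[0,T]$, the inclusion \eqref{incl} with the additional drift $B(X)\dd t$ has a strong solution. It is the only solution which becomes an energy solution of \eqref{incl} after the Girsanov transformation that removes $B$.
\end{Coro}
\Proof Let $f$ be bounded and adapted. The law of $W^f$ is equivalent to that of $W$. So the process $X^f$, obtained by evaluating $X(\cdot,x)$ at the noise $W^f$, is well defined, and it is the limit in probability of $\bar X^n(\cdot,x,W^f)$. By \eqref{contr},
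\[
|X^f_t-X^g_t|\le\int_0^t|f-g|\,\dd s .
\]
Picard iteration and Gronwall's lemma show that the equation $Y=X^{B(Y)}$ has exactly one continuous adapted solution, and that it is adapted to $W$. By Theorem \ref{T2}, this equation characterizes the solutions described in the statement.\EProof

We end with an example in which $U$ is defined only almost everywhere. Let $D=(0,1)^2$, let $\Lambda=-\frac1{2\pi}\Delta$ with Dirichlet conditions, and take $H=H^{-1}(D)$ with norm $|\Lambda^{-1/2}\cdot|_{L^2}$. With $A=\Lambda^2$, the measure $\mu$ is the Gaussian free field.

Fix $0<\gamma\le2$ and a nonnegative $\chi\in C_c(D)$. Let $\phi_\varepsilon$ be a smooth mollification of $\phi$ at scale $\varepsilon$. Set $a_\varepsilon=1$ if $\gamma<2$, and $a_\varepsilon=\sqrt{\log(1/\varepsilon)}$ if $\gamma=2$. The measures
\[
M^\pm_\varepsilon(\phi)=a_\varepsilon\exp\Big(\pm\gamma\phi_\varepsilon-\frac{\gamma^2}2\operatorname{Var}_\mu\phi_\varepsilon\Big)\dd x
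\]
converge locally, in $\mu$-probability, to the multiplicative chaos measures $M^\pm(\phi)$; see \cite[Section 2]{Pow} and the references there. Put $U_\varepsilon=\int\chi\,\dd(M^+_\varepsilon+M_\varepsilon^-)$.

\begin{Coro}\label{C3}
For every initial condition in $H^{-1}(D)$, the equation
\begin{equation}\label{CH}
\dd\Phi=-\Lambda\big(\Lambda\Phi+\gamma\chi\,(M^+(\Phi)-M^-(\Phi))\big)\dd t+\sqrt2\,\dd W
\end{equation}
has a strong solution, which is pathwise unique among energy solutions. It is the limit in probability, in $C([0,T];H^{-1}(D))$, of the solutions of \eqref{pen} with potential $U_\varepsilon$.
\end{Coro}
\Proof Choose a sequence $\varepsilon_j\to0$ along which the measures converge almost surely, and let $U=\limsup_jU_{\varepsilon_j}$. This function is convex, Borel, nonnegative and finite almost everywhere. So (H) holds, $\nu$ is equivalent to $\mu$, and $K=H$.

For almost every $\phi$ and all $z\in H_N$,
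\[
U(\phi+z)=\sum_\pm\int\chi\,e^{\pm\gamma z}\,\dd M^\pm(\phi).
\]
Hence $\varsigma_N=0$, and $\nabla_NU$ is the projection on $H_N$ of the nonlinear term of \eqref{CH}. Theorem \ref{T2} gives existence and uniqueness. Finally $e^{-U_\varepsilon}\to e^{-U}$ in $L^1(\mu)$, and Theorem \ref{T1}(iii) gives the convergence.\EProof

The second order analogue of \eqref{CH} has been studied for subcritical exponents in \cite{HKK}, \cite{KN} and \cite{L1reg}. We know of no earlier result for the fourth order equation.

\end{document}
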